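\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\title{Naked singularities for the massless Einstein--Vlasov system\\[3pt]
from regular initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct naked singularities for the spherically symmetric massless
Einstein--Vlasov system in $3+1$ dimensions. For any prescribed $N$, the
distribution function is bounded, of class $C^N$, and compactly supported
in momentum. No trapped sphere forms, and future null infinity is
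incomplete. We also obtain compactly supported $C^N$ data on $\mathbb R^3$
whose solution in Schwarzschild coordinates breaks down in finite time.
The method resembles the layer amplification used by Zheng \cite{Zheng} for
the porous media equation. The matter is a continuum of layers, all present
in the data and each prescribed at the time it turns around. A ray identity
equates the gravitational gain of an incoming layer with the net flux of
the other layers, and this flux has a sign. For impact parameters just above
$1/\sqrt3$, the gain can be raised until the seeds vanish to any given order,
while the outgoing matter still escapes. Massive particles and $C^\infty$
data are not treated.
\end{abstract}

\tableofcontents

\section{Introduction: identities and amplification}

The massless Einstein--Vlasov system for a Lorentzian metric $g$ and a
distribution function $f\ge0$ is
\begin{equation}\label{EV}
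 \Ric-\tfrac12(\operatorname{tr}_g\Ric)\,g=8\pi T,\qquad
 T_{ij}=\int f\,p_ip_j\,d\varpi,\qquad
 f\ \text{is constant along null geodesics}.
\end{equation}
Here $f$ is defined on future-directed null momenta, and
$d\varpi=d^3p/|p|$ in an orthonormal frame. All solutions below are
spherically symmetric. We write $r$ for the area radius, $m$ for the
Hawking mass, and
\[
 \nu=g(\nabla r,\nabla r),\qquad \mu=1-\nu=2m/r .
\]
Collisionless matter develops no singularities on a fixed regular
background. It is a long-standing question whether it can produce a naked
singularity under its own gravity, starting from a regular distribution
function; see \cite{Andreasson,RV1,RV2}. We show that massless particles can.

\begin{theorem}\label{main}
Let $N\ge1$. There is a solution of \eqref{EV} on
$\mathcal M=\{-1\le u<0,\ r\ge0\}$ with
\begin{equation}\label{bondi}
 g=-2k(y)\,du\,dr-k(y)n(y)\,du^2+r^2g_{S^2},\qquad y=r/|u|,
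\end{equation}
and the following properties.
\begin{enumerate}
\item[(i)] The functions $k,n$ are positive and $C^{N+3}$. For small $y$,
$k=n=1$ and $f=0$. The function $f$ is bounded and $C^N$. Over each compact
subset of $\mathcal M$, its support is compact and avoids $p=0$.
\item[(ii)] One has $\sup\mu<1$. As $r\to\infty$ at fixed $u$, the functions
$k,n$ have a common positive finite limit, and $m\to M_B|u|$ with
$0<M_B<\infty$.
\item[(iii)] On a timelike curve $y=y_1$, which has finite length,
$\Ric_{ij}\Ric^{ij}$ is a positive multiple of $|u|^{-4}$. No future
development of the cone $u=-1$ with a $C^2$ metric properly extends
$\mathcal M$.
\item[(iv)] The generators of every cone $u=\mathrm{const}$ are future
complete. The ingoing radial null geodesics that start on $u=-1$ at large
$r$, normalized by $g(p,-\nabla u)=-1$, have uniformly bounded affine length.
\end{enumerate}
\end{theorem}

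Properties (iii) and (iv) say that the maximal development has an incomplete
future null infinity. This is the definition of a naked singularity in
\cite{ChristodoulouCQG,RSR}. The data in Theorem~\ref{main} have finite Bondi
mass, but the matter reaches arbitrarily large radii. Our second result
concerns compactly supported Cauchy data.

\begin{theorem}\label{cauchy}
Let $N\ge1$. There are $t_*<\infty$ and a classical solution of \eqref{EV}
on $[0,t_*)\times\mathbb R^3$ in Schwarzschild coordinates,
\[
 g=-e^{2\alpha}dt^2+e^{2\lambda}dr^2+r^2g_{S^2},\qquad
 \alpha(t,\infty)=\lambda(t,0)=0,
\]
with $f(0)\in C^N_c(\mathbb R^3\times(\mathbb R^3\setminus\{0\}))$ and
$\sup\mu<1$. As $t\uparrow t_*$, both $\sup_r\Ric_{ij}\Ric^{ij}$ and the
largest momentum in the support of $f(t)$ tend to infinity.
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{sec-physical} and
Theorem~\ref{cauchy} in Section~\ref{sec-cauchy}. The second theorem shows
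that large-data global existence in Schwarzschild coordinates fails for
massless particles.

The results have three limitations. The particles have zero rest mass. The
solution depends on $N$ and is not $C^\infty$. Finally, we claim no stability,
so the results do not contradict weak cosmic censorship for generic data.

The rest of this section sets up the equations, identifies the layers and
their gain, and explains how the gain controls the regularity of the data.

\subsection{The equations in similarity coordinates}

Away from the past light cone of the singular point, the metric will be
\begin{equation}\label{metric}
 g=r^2\bigl[z(x)(-d\tau^2+dx^2)+g_{S^2}\bigr],\qquad r=e^{-\tau}\varrho(x).
\end{equation}
Inside that cone $z>0$, and outside it $z<0$. Primes denote $x$-derivatives.
Set
\[
 s=\frac{\varrho'}{\varrho},\qquad h=-\frac{z'}{2z},
 \qquad\text{so that}\qquad \nu=\frac{s^2-1}{z}.
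\]
The choice $\varrho=\sinh x$, $z=\varrho^{-2}$ gives the interior of a past
light cone in Minkowski space, with time $t=-e^{-\tau}\cosh x$.

Since $\partial_\tau$ is a homothety, $E=-p_\tau$ is conserved along null
geodesics. So is the angular momentum $L$. For $E>0$ define the impact
parameter $\beta$ and the factor $c$ by
\[
 \beta=L/E,\qquad c=\sqrt{1-\beta^2z}.
\]
Then $p_x=\pm cE$ and $dx/d\tau=\pm c$. We call the upper sign outgoing and
the lower sign ingoing.

Fix
\begin{equation}\label{profile}
 \beta_0=\frac1{\sqrt3},\qquad \beta_1=\beta_0+\delta,\qquad
 \beta_1^2\le\frac12,\qquad
 0\le\Gamma\in C_c^\infty((\beta_0,\beta_1)),\qquad \int\Gamma=1 .
\end{equation}
Write $\av F=\int F(\beta)\Gamma(\beta)\,d\beta$, where the integral runs over
$\beta^2z<1$. The outgoing and ingoing particles are described by weights
$a(x,\beta)$ and $b(x,\beta)$ satisfying
\begin{equation}\label{weights}
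 a'=2(c^{-1}-s)a,\qquad b'=-2(c^{-1}+s)b .
\end{equation}
Their moments are
\[
 J=\av{a-b},\qquad P=\av{c(a+b)},\qquad \Sigma=\av{(a+b)/c},\qquad
 \Pi=\av{\beta^2(a+b)/c}=\frac{\Sigma-P}{z}.
\]
The Einstein equations reduce to
\begin{align}
 h&=s-J,\label{flux}\\
 s^2+2Js&=1+z+2P,\label{constraint}\\
 s'&=1-s^2+2Js-\Sigma-P .\label{density}
\end{align}

\subsection{The layers and the ray identity}

We prescribe each particle at its turning point $c=0$, and not on the initial
hypersurface. For a constant amplitude $A$, the turning condition is
\begin{equation}\label{turning}
 a=b=A\varrho^{-2}\qquad\text{when }\beta^2z=1 .
\end{equation}
Put $\Lambda=r\sqrt{a/A}$ on the outgoing branch and $\Lambda=r\sqrt{b/A}$ on
the ingoing branch. By \eqref{weights}, $\Lambda$ is constant along geodesics.
By \eqref{turning}, it equals $e^{-\tau}$ at the turning point. A
\emph{layer} consists of the particles with one value of $\Lambda$.

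Where $z>0$, the observers $x=\mathrm{const}$ measure the particle energy
$\mathcal E=E/(r\sqrt z)$. Equation \eqref{flux} gives the ray identity
\begin{equation}\label{ray}
 \frac{d}{d\tau}\log\mathcal E=1\mp cJ .
\end{equation}
The term $1$ is already present in Minkowski space. The gravitational gain of
an ingoing particle is therefore $cJ$. At any point, the outgoing particles
turned earlier, and at a larger scale, than the ingoing ones will. Thus
$a\ge b$ and $J\ge0$: the preceding layers amplify the next ones. The
asymptotic gain
\[
 \kappa=\lim_{x\to\infty}J(x)
\]
is the blue-shift exponent of the past light cone.

\subsection{The small earlier history}\label{intro-history}

The moments do not depend on how the energy of a layer is shared among its
particles. We use this freedom to give all layers comparable initial particle
energies. Fix $0\le\varphi\in C_c^\infty((1,2))$ with
$\int\varphi(e)e^3\,de=1$, and set
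\begin{equation}\label{fdef}
 f=\frac{A\Gamma(\beta)}{8\pi^2\beta}\,\Lambda^{4\kappa-2}\,
     \varphi\!\left(\frac{E}{\Lambda^{1-\kappa}}\right).
\end{equation}
We take $f=0$ where $E\le0$, and on the ingoing branch when $b=0$.

The layer $\Lambda$ turns at radius of order $\Lambda$, with particle energy
of order $\Lambda^{-\kappa}$. On the initial cone its particles have energy
of order one. Their angular momentum, and their distance from the past light
cone, are of order $\Lambda^{1-\kappa}$. The seed has height
$\Lambda^{4\kappa-2}$. Hence the seeds vanish at their accumulation set to order
\begin{equation}\label{qdef}
 q=\frac{4\kappa-2}{1-\kappa}.
\end{equation}
Section~\ref{sec-physical} makes this count precise. A bounded $f$ requires
$\kappa\ge1/2$, because an energy density $\Lambda^{-2}$ must be carried by
particles of energy $\Lambda^{-\kappa}$. We obtain $C^N$ data when $q>N$.
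The task is thus to bring $\kappa$ close to one.

\subsection{The critical impact parameter}

We increase $A$ from zero and solve outward from a flat core. The construction
stops if $h$ reaches zero, that is, if a barrier for the particles appears.
When all impact parameters are at least $1/\sqrt3$, the function $h$ can
reach zero only transversally. A zero can then first appear only at
$x=\infty$, and this forces $\kappa$ through all of $(0,1)$.

The exterior imposes an upper bound on the impact parameters. The matter
escapes if it crosses the past light cone moving outward, with $\mu<2/3$.
For $\beta=1/\sqrt3$, the value of $\mu$ on the cone is
$4\kappa/(3+3\kappa)$, which is below $2/3$ for every $\kappa<1$.
Both requirements are therefore met by \eqref{profile}, once $\delta$ is
small in terms of $\kappa$.

\subsection{Related work on the Einstein--Vlasov system}

Rein and Rendall \cite{RR} developed the Cauchy theory in Schwarzschild
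coordinates for $C^1_c$ data and massive particles, and proved global existence
for small data. A first singularity must occur at the center \cite{RRS};
see \cite{DR} for a geometric extension principle. For massless particles,
small data disperse \cite{Dafermos,Taylor}. The survey \cite{Andreasson}
describes the large-data problem.

Two earlier constructions are closest to ours. Mart\'in-Garc\'ia and Gundlach
\cite{MG} described the self-similar solutions of the massless system and
computed examples numerically. The use of the homothetic conserved quantity,
and the freedom to redistribute particle energies, appear in their work.
They concluded that the distribution function cannot be bounded. The scaling
in Section~\ref{intro-history} agrees with this when $\kappa<1/2$, but
Theorem~\ref{main} shows that it is not a general obstruction.

Rendall and Vel\'azquez \cite{RV1,RV2} rigorously constructed singular
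solutions of dust-like type, in which $f$ is a measure concentrated on a
hypersurface of phase space. The asymptotically flat examples in \cite{RV2}
are veiled, not naked. Their shooting argument for a self-similar profile is
the precedent for Section~\ref{sec-gain}. To our knowledge, no naked
singularity was previously known to form from a bounded distribution function.

\subsection{Related work on naked singularities}

Christodoulou constructed naked singularities for dust \cite{ChristodoulouDust}
and for a scalar field \cite{ChristodoulouScalar}. We follow the latter paper
in using self-similar Bondi coordinates and data on an outgoing cone.
The vacuum examples are due to Rodnianski and Shlapentokh-Rothman
\cite{RSR,SR}. These scalar and vacuum solutions have low H\"older regularity
across the past light cone. Guo, Had\v zi\'c, and Jang \cite{GHJ} constructed
smooth examples for a perfect fluid, following Ori and Piran \cite{OP}.
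Dust and perfect fluids, unlike collisionless matter, already form
singularities in Minkowski space.

\subsection{Relation to layer constructions for fluids}

Our proof has parallels with that of Zheng's unforced blow-up theorem for the incompressible
porous media equation \cite{Zheng}. That paper builds on the cascade of
C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} and on the Euler construction
\cite{OpenAI}. It shares three features with ours. Every layer belongs to the initial
data. Each layer is fixed by a condition at a later time and traced backward.
An exact identity for logarithmic growth, with a one-sided bound, makes the
earlier history small. Here \eqref{turning} is the later-time condition and
\eqref{ray} is the identity.

The implementation is different. Our layers form an exactly self-similar
continuum, so one Volterra equation replaces the high-frequency expansion and
the stage induction. The price is that the gain is a power of the scale, which
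is why the regularity is finite. No theorem of \cite{Zheng} is used.

\subsection*{Organization and notation}

Section~\ref{sec-reduction} justifies the reduced system.
Sections~\ref{sec-interior} and \ref{sec-gain} solve it inside the past light
cone and select the amplitude. Sections~\ref{sec-cone} and \ref{sec-exterior}
continue the solution across the cone and to infinity.
Sections~\ref{sec-physical} and \ref{sec-cauchy} prove the theorems.
Appendix~\ref{appendix} computes the two tensors in \eqref{EV}.

In Sections~\ref{sec-interior} and \ref{sec-gain}, constants are independent
of $A$ unless stated otherwise. We write $F\asymp G$ when $F/G$ lies between
two positive constants.

\section{The reduced system}\label{sec-reduction}

\begin{lemma}\label{reduction}
Suppose \eqref{weights}--\eqref{density} hold on an interval of $x$. Assume
either that $z>0$ and \eqref{turning} holds, or that $z<0$ and $b=0$.
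If the metric \eqref{metric} and the function \eqref{fdef} are smooth, they
solve \eqref{EV}.
\end{lemma}
\begin{proof}
Along an outgoing geodesic, $d\tau=dx/c$, so
\[
 \frac{d}{dx}\log(r^2a)=-\frac2c+2s+\frac{a'}a=0 .
\]
The same holds for $r^2b$ along an ingoing geodesic, and the two quantities
agree at a turning point. Thus $f$ is a function of conserved quantities.
The Vlasov equation follows, and $T$ is divergence free.

By \eqref{Tcomponents} and \eqref{Gcomponents}, the $\tau x$, $xx$, and
$\tau\tau$ components of the Einstein equation are \eqref{flux},
\eqref{constraint}, and \eqref{density}. The difference of the two sides of
the Einstein equation is then a multiple $\psi\,r^2g_{S^2}$ of the sphere
metric. Its divergence vanishes. The $\tau$-component of that divergence is
$-2\psi\,\partial_\tau r/r=2\psi$, so $\psi=0$.
\end{proof}

\begin{lemma}\label{identities}
Assume \eqref{weights}, \eqref{flux}, \eqref{constraint}, and one of the two
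alternatives in Lemma~\ref{reduction}. Where $s+J\ne0$, equation
\eqref{density} holds, and
\begin{align}
 h'&=z\,(2-3\nu-3\Pi),\label{hprime}\\
 \mu'&=2(s\Sigma-J)/z-s\mu .\label{muprime}
\end{align}
\end{lemma}
\begin{proof}
Since $c'=h(1-c^2)/c$, differentiation gives
\begin{equation}\label{JP}
 J'=2\Sigma-2sJ,\qquad P'=h(\Sigma-P)+2J-2sP .
\end{equation}
There are no boundary terms, because $a-b$ and $c(a+b)$ vanish at a turning
point. Differentiate \eqref{constraint}, insert \eqref{JP}, and eliminate $z$
by \eqref{constraint}. The result is
\[
 (s+J)s'=P'-sJ'-hz=(s+J)(1-s^2+2Js-\Sigma-P),
\]
which proves \eqref{density}. Next,
\[
 h'=s'-J'=1-s^2+4Js-3\Sigma-P=2z-3(s^2-1)-3(\Sigma-P).
\]
This is \eqref{hprime}. Finally, \eqref{constraint} says that
$z\mu=2(Js-P)$. Hence
\[
 \nu'=\frac{2ss'}z+2h\nu=\frac{2s(Js-P)-2(s\Sigma-J)}{z}
     =s\mu-\frac{2(s\Sigma-J)}z .\qedhere
\]
\end{proof}

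\section{The interior problem}\label{sec-interior}

Inside the past light cone put $R=z^{-1/2}$ and $W=\varrho/R$. Then $R'=hR$,
and \eqref{flux} becomes $W'=JW$. We use $R$ as the independent variable for
as long as $h>0$. For $R\le\beta_0$ there are no particles, and we take the
Minkowski solution
\[
 R=\sinh x,\qquad W=1,\qquad h=\sqrt{1+R^{-2}} .
\]

\subsection{A Volterra equation}

Given a positive continuous function $h$, define
\begin{equation}\label{volterra-data}
 \begin{gathered}
 \Delta(R,\beta)=\int_\beta^R\frac{d\rho}{h(\rho)\sqrt{\rho^2-\beta^2}},\qquad
 W^2=1+4A\int_{\beta_0}^R\frac{\av{\sinh2\Delta(\rho,\cdot)}}{\rho^3h(\rho)}\,d\rho,\\
 a=\frac{Ae^{2\Delta}}{W^2R^2},\qquad b=\frac{Ae^{-2\Delta}}{W^2R^2}.
 \end{gathered}
\end{equation}
With $dx=dR/(hR)$, one has $\Delta'=1/c$ and $W'=JW$. Thus \eqref{weights},
\eqref{flux}, and \eqref{turning} hold, and $J\ge0$. The remaining equation
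\eqref{constraint} is
\begin{equation}\label{volterra}
 h=\mathcal F_A[h]:=\sqrt{1+R^{-2}+J^2+2P}-2J .
\end{equation}

\begin{proposition}\label{local}
For each $A\ge0$, equation \eqref{volterra} has a unique positive continuous
solution on a maximal interval $[\beta_0,R_*(A))$. If $R_*(A)<\infty$, then
$\inf h=0$. On compact subintervals, the solution persists and depends
continuously on $A$. Joined to the Minkowski core, it is smooth. If $A>0$,
then for any $\kappa$ it gives a smooth solution \eqref{metric}, \eqref{fdef}
of \eqref{EV}.
\end{proposition}
\begin{proof}
\textbf{Step 1. Existence.}
Let $h_1,h_2\ge\eta>0$, and let $R$ and $A$ range over bounded sets. Then
$\Delta$ is bounded and $W\ge1$. Moreover,
\[
 \int_{\beta_0}^\rho\frac{\Gamma(\beta)\,d\beta}{\sqrt{\rho^2-\beta^2}}
 \le\frac\pi2\|\Gamma\|_\infty .
\]
Exchanging the order of integration in \eqref{volterra-data} therefore gives
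\[
 |\mathcal F_A[h_1]-\mathcal F_A[h_2]|(R)
 \le C\int_{\beta_0}^R|h_1-h_2|\,d\rho,
\]
with $C$ depending on $\eta$, $\Gamma$, and the bounded sets. The operator is
also Lipschitz in $A$. Picard iteration and Gronwall's inequality give local
existence, uniqueness, and continuous dependence. If $R_*<\infty$ and
$\inf h>0$, then $\mathcal F_A[h]$ has a positive limit at $R_*$, and the
iteration can be restarted there.

\textbf{Step 2. Smoothness.}
Let $\vartheta\in(0,\pi)$ be the angle between $p$ and $\partial_x$ for the
observers $x=\mathrm{const}$, so that $\beta=R\sin\vartheta$. The function
\[
 D(R,\vartheta)=\int_0^{R\cos\vartheta}\frac{d\zeta}{\rho\,h(\rho)},
 \qquad \rho=\sqrt{R^2\sin^2\vartheta+\zeta^2},
\]
equals $\Delta$ on the outgoing branch and $-\Delta$ on the ingoing branch.
It is $C^j$ when $h$ is $C^j$. So is
\[
 \Sigma=\frac{A}{W^2R}\int_0^\pi\Gamma(R\sin\vartheta)e^{2D}\,d\vartheta .
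\]
The identities \eqref{JP} hold for continuous $h$, since $1/c$ is integrable
in $\beta$. They show that $J,P\in C^{j+1}$, and then $h\in C^{j+1}$ by
\eqref{volterra}. Hence $h$ is smooth. So is $f$, because
$\Lambda=e^{D-\tau}$. Since $s+J=h+2J>0$, Lemmas~\ref{identities} and
\ref{reduction} apply.
\end{proof}

\subsection{Bounds independent of the amplitude}

\begin{lemma}\label{bounds}
On $[\beta_0,R_*(A))$ one has $s>1$, $0<\nu\le1$, and $h^2\le10$.
For $1\le R\le\widetilde R<R_*(A)$,
\begin{equation}\label{farbounds}
 \Delta\ge\Delta_0>0,\qquad J+P+\Sigma\le C,\qquad
 |h(\widetilde R)^2-h(R)^2|\le CR^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Write \eqref{constraint} as
\begin{equation}\label{factored}
 (s-1)(s+1+2J)=z-2(J-P).
\end{equation}
Since $a\ge b$ and $1-c\le\beta^2z$,
\[
 J-P\le\av{(1-c)(a-b)}\le\beta_1^2zJ\le zJ/2 .
\]
If $s\le1$, then $J=s-h<1$, so the right side of \eqref{factored} is positive.
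Its left side is not, because $s>0$. Hence $s>1$ and $\nu>0$.
As $s\Sigma\ge J$, equation \eqref{muprime} gives $\mu\ge0$.

By \eqref{hprime}, $h'\le2z$, so $h^2+2z$ is nonincreasing. At $R=\beta_0$
it equals $10$.

Now let $R\ge1$. Then $c\ge2^{-1/2}$ and
$\Delta\ge\Delta_0:=10^{-1/2}\log\sqrt2$. From
$a+b=(a-b)\coth2\Delta$ we get $P\le\Sigma\le CJ$. Since $s>J$,
equation \eqref{constraint} gives $3J^2\le2+CJ$. Thus $J$, $P$, $\Sigma$,
and $\Pi$ are bounded. Equation \eqref{hprime} now gives $|h'|\le Cz$, that
is, $|(h^2)'|\le C|z'|$. Integration completes the proof.
\end{proof}

\section{Quantitative amplification and the choice of amplitude}\label{sec-gain}

The next lemma is where the lower bound $\beta^2\ge1/3$ is decisive.

\begin{lemma}[Transversality]\label{transversal}
For each $R_1\ge1$ there is $\eta\in(0,1)$ with the following property.
At any point of any solution where $\beta_0\le R\le R_1$ and $h\le\eta$,
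one has $h'\le-\eta$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of solutions and points with $h\to0$,
$\liminf h'\ge0$, and $z\in[R_1^{-2},3]$. By \eqref{hprime}, $\nu$ and $\Pi$
are bounded along it. Since $J,P\le\Sigma\le3\Pi$, a subsequence of all these
quantities converges. The limits satisfy $z>0$, $\nu\ge0$, $s=J$, and
\[
 J^2=1+z\nu,\qquad 3J^2=1+z+2P,\qquad \Sigma=P+z\Pi,\qquad
 \nu+\Pi\le\tfrac23 .
\]
They also satisfy $J\le\Sigma\le3\Pi$ and, by Cauchy--Schwarz,
$J^2\le\Sigma P$.

If $\nu\ge1/3$, then $J>1$ and $\Pi>1/3$, which contradicts
$\nu+\Pi\le2/3$. Hence $\nu<1/3$. The displayed relations give
\[
 0\le P=1+z\Bigl(\frac{3\nu}2-\frac12\Bigr),\qquad
 \Sigma\le1+z\Bigl(\frac\nu2+\frac16\Bigr).
\]
The first bracket is negative and the second is positive. Therefore
\[
 \Sigma P\le1+z\bigl(2\nu-\tfrac13\bigr)<1+z\nu=J^2,
\]
a contradiction.
\end{proof}

Call $A$ \emph{admissible} if $R_*(A)=\infty$. By \eqref{farbounds}, the limit
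$h_\infty(A)=\lim_{R\to\infty}h(R)$ then exists, and
\begin{equation}\label{hlimit}
 |h(R)^2-h_\infty^2|\le CR^{-2}\qquad(R\ge1).
\end{equation}

\begin{proposition}\label{gain}
For every $\Gamma$ as in \eqref{profile} and every $\kappa\in(0,1)$, there is
an admissible $A>0$ with $h_\infty(A)=1-\kappa$. For this solution,
$s\to1$ and $J\to\kappa$ as $R\to\infty$.
\end{proposition}
\begin{proof}
\textbf{Step 1. The admissible set is closed.}
Fix $R_1\ge1$ and take $\eta$ from Lemma~\ref{transversal} with $2R_1$ in
place of $R_1$. Every admissible solution satisfies
\begin{equation}\label{hlower}
 h>\eta\qquad\text{on }[\beta_0,R_1].
\end{equation}
Indeed, suppose $h\le\eta$ at some point of this interval. From that point
until $2R_1$, we would have $d(h^2)/d\log R=2h'\le-2\eta$. This would give
$h(2R_1)^2\le\eta^2-2\eta\log2<0$.

Let $A$ be a limit of admissible amplitudes, and suppose $R_*(A)<\infty$.
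Continuous dependence and \eqref{hlower} give $\inf h>0$ for $A$.
This contradicts Proposition~\ref{local}.

\textbf{Step 2. The admissible set is bounded.}
By \eqref{hlower}, the interval $\beta_0\le R\le1$ has bounded length in $x$.
On it, \eqref{hprime} gives
\[
 h'\le2z-3(s^2-1)\le9-3J^2 .
\]
Since $h$ starts at $2$ and stays positive, $\int J^2\,dx\le C$ on this
interval. Hence $W\le C$ at $R=1$. At that point,
\[
 C\ge J=2AW^{-2}\av{\sinh2\Delta}\ge2AW^{-2}\sinh2\Delta_0 ,
\]
which bounds $A$.

\textbf{Step 3. The intermediate value argument.}
By \eqref{hlimit}, $h_\infty$ is a uniform limit of continuous functions on
the admissible set. It is therefore continuous there.

Suppose $h_\infty(A)>0$. Choose $R_1\ge1$ with $h(R_1)^2>2CR_1^{-2}$, where
$C$ is the constant in \eqref{farbounds}. This inequality persists for nearby
amplitudes. For those amplitudes, \eqref{farbounds} keeps $h$ away from zero
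beyond $R_1$, so they are admissible.

The amplitude $0$ is admissible, with $h_\infty(0)=1$. By Steps 1 and 2, its
connected component in the admissible set is a compact interval $[0,A_*]$.
The preceding paragraph forces $h_\infty(A_*)=0$. Thus $h_\infty$ takes the
value $1-\kappa$ in $(0,A_*)$. Finally, $0<s^2-1=z\nu\le z$ gives $s\to1$,
and $J=s-h\to\kappa$.
\end{proof}

\section{Crossing the past light cone}\label{sec-cone}

From now on, fix $\kappa\in(1/2,1)$ so that the number $q$ in \eqref{qdef}
exceeds $N$. Fix $\Gamma$, and take $A$ from Proposition~\ref{gain}.
The width $\delta$ will be restricted in Section~\ref{sec-exterior}, in terms
of $\kappa$ only. Constants may now depend on the solution.

\begin{lemma}\label{asymptotics}
As $x\to\infty$, one has $z\asymp e^{-2(1-\kappa)x}$. The weight $a$
converges in $C^\infty([\beta_0,\beta_1])$ to a positive function $a_c$ with
$\av{a_c}=\kappa$. For $0<z\le1$,
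\begin{equation}\label{conormal}
 b=z^{2/(1-\kappa)}B(z,\beta),\qquad
 |(z\partial_z)^i\partial_\beta^j\log B|\le C_{ij}\quad(i,j\ge0).
\end{equation}
\end{lemma}
\begin{proof}
The function $h$ is bounded below, so $\int^\infty z\,dx<\infty$.
By \eqref{hlimit}, $h=1-\kappa+O(z)$. This gives the estimate for $z$.

The quantities $s-1$ and $c^{-1}-1$ are $O(z)$, and so are the
$\beta$-derivatives of $c^{-1}$. Hence $\log a$ and $\Delta-x$ converge with
all $\beta$-derivatives. Since $b=ae^{-4\Delta}$, we obtain \eqref{conormal}
for $i=0$. In particular $b\to0$, so $\av{a_c}=\lim J=\kappa$.

For $R\ge1$, the triple $(z,a,b)$ is a bounded solution of an autonomous
ordinary differential equation in $\mathbb R\times C^j\times C^j$. Its right
side is smooth, because $s=\sqrt{1+z+J^2+2P}-J$. All $x$-derivatives of the
triple are therefore bounded. The same is true of
\[
 (\log B)'=-2c^{-1}-2s+4h/(1-\kappa).
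\]
Since $z\partial_z=-(2h)^{-1}\partial_x$, this proves \eqref{conormal}.
\end{proof}

Introduce
\begin{equation}\label{change}
 u=-e^{x-\tau},\qquad y=\frac r{|u|}=\varrho e^{-x},\qquad
 \sigma=\frac{s-1}z=\frac\nu{1+s}.
\end{equation}
Then $(\log y)'=z\sigma$. In the interior, $y$ increases from $0$ to a finite
limit $y_c$. Substituting
\[
 d(\tau-x)=\frac{du}{|u|},\qquad
 2\,d\log r=(s-1)\,d(\tau+x)-(s+1)\,d(\tau-x)
\]
into \eqref{metric} gives the Bondi form \eqref{bondi}, with
\begin{equation}\label{kn}
 k=y/\sigma,\qquad n=y(1+s)=\nu k .
\end{equation}
In the flat core, $k=n=1$. The calculation holds for either sign of $z$.
It can be reversed by setting $dx=d\log y/(z\sigma)$ and $\tau=x-\log|u|$.

\begin{proposition}\label{crossing}
The functions $z,\sigma,k,n$, and $a$ extend across $y=y_c$ as $C^{N+3}$
functions of $y$, with $a$ smooth in $\beta$ and $dz/dy<0$ at $y_c$.
For $y>y_c$ close to $y_c$, they solve \eqref{weights}--\eqref{density} with
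$b=0$. On the cone,
\begin{equation}\label{conevalues}
 z=0,\qquad s=1,\qquad
 \nu=2\sigma=\nu_c:=\frac{1-\av{\beta^2a_c}}{1+\kappa}>0 .
\end{equation}
\end{proposition}
\begin{proof}
Set $\tilde b=b/z=z^{q+3}B$ for $z>0$, and $\tilde b=0$ for $z\le0$.
By \eqref{conormal} and $q>N$, this is a $C^{N+3}$ function of $z$ with values
in each $C^j([\beta_0,\beta_1])$. We regard it as given.

Dividing \eqref{factored} by $z$ gives
\[
 \sigma(2+z\sigma+2J)
 =1-2\Bigl\langle\frac{\beta^2a}{1+c}-(1+c)\tilde b\Bigr\rangle,
 \qquad J=\av{a-z\tilde b}.
\]
In the interior $0<\sigma<1/2$, so the limit $z\to0$ gives
\eqref{conevalues}. Here $\av{\beta^2a_c}\le\kappa/2<1$.
At the limit, the $\sigma$-derivative of the left side is $2+2\kappa$.
The implicit function theorem expresses $\sigma$ smoothly in terms of
$(z,a,\tilde b)$ near $(0,a_c,0)$.

With $h=1+z\sigma-J$, which is close to $1-\kappa$, the remaining equations are
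\[
 \frac{d\log a}{dz}=\frac1h\Bigl(\sigma-\frac{\beta^2}{c(1+c)}\Bigr),\qquad
 \frac{d\log y}{dz}=-\frac\sigma{2h}.
\]
This system is regular at $z=0$, with $C^{N+3}$ coefficients. Its solution
through $(a_c,y_c)$ agrees with the interior solution for $z>0$ and continues
it to $z<0$. Since $dy/dz<0$, we may use $y$ as the variable. Near the cone
$s+J>0$, so Lemma~\ref{identities} supplies \eqref{density}.
\end{proof}

\section{The exterior solution and escape of the matter}\label{sec-exterior}

Outside the cone $b=0$. Use $\xi=\log y$ as the variable, and put
\[
 v=\frac{\beta^2}{\sigma(1+c)},\qquad \omega=\frac vc,\qquad
 K=\av{a\omega v},\qquad s=1+z\sigma,\qquad J=\av a,\qquad h=s-J .
\]
These definitions imply
\begin{equation}\label{algebra}
 c=1+v(1-s),\qquad 1-\omega=\frac{1-sv}c,\qquad
 (1-\omega)(1+v)=1-s\omega v .
\end{equation}
In particular, $\Sigma+P-2J=(s-1)^2K$. Since $d\xi=z\sigma\,dx$, equations
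\eqref{weights}, \eqref{flux}, and \eqref{density} become
\begin{equation}\label{exterior}
 z_\xi=-\frac{2h}\sigma,\qquad \sigma_\xi=\sigma(1-K),\qquad
 a_\xi=2(\omega-1)a .
\end{equation}
This is a smooth system in $\mathbb R^2\times C^j([\beta_0,\beta_1])$ as long
as $\sigma>0$ and $\beta_1^2z<1$. We solve it from the cone values at
$\xi_c=\log y_c$. Near the cone, the solution is that of
Proposition~\ref{crossing}.

\subsection{The mass and angle identities}

Equation \eqref{constraint} is equivalent to
\begin{equation}\label{massformula}
 \mu=2\sigma\av{a(1+v)},\qquad\text{where}\quad \mu=1-\nu,\quad
 \nu=\sigma(1+s).
\end{equation}
We check that it propagates. From \eqref{exterior},
\[
 (\log v)_\xi=K-1-h\omega,\qquad \nu_\xi=2\sigma(J-sK).
\]
By \eqref{algebra}, $J-sK=\av{a(1+v)(1-\omega)}$. Therefore
\begin{align*}
 \bigl(2\sigma\av{a(1+v)}\bigr)_\xi
 &=2\sigma\bigl\langle a[(1+v)(2\omega-1-K)+v(K-1-h\omega)]\bigr\rangle\\
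 &=2\sigma\bigl[-2(J-sK)+J-(J+h)K\bigr]=-\nu_\xi .
\end{align*}
So \eqref{massformula} holds throughout, and
\begin{equation}\label{massdecay}
 \mu_\xi=-2\sigma\av{a(1+v)(1-\omega)} .
\end{equation}

Thus $\mu$ decreases while $\omega<1$. To preserve this condition, introduce
$Z=\nu v^2/\beta^2$. Geometrically, $Z=\tan^2(\theta/2)$, where $\theta$ is the
angle from the outward direction seen by the observers $r=\mathrm{const}$.
Using $\beta^2=\sigma v(1+c)$ and \eqref{algebra}, we find
\begin{equation}\label{omegaZ}
 1-\omega=\frac{(1+s)(1-Z)}{(1+s)+(1-s)Z}.
\end{equation}
The formulas for $\nu_\xi$ and $v_\xi$ give
\begin{align}
 \tfrac12(\log Z)_\xi
 &=\frac{J+K}{1+s}+J\omega-(1+s\omega)\nonumber\\
 &=(1+s\omega)\Bigl(\frac\mu{2\nu}-1\Bigr)
   +\frac{\av{\tilde a\,(\omega-\tilde\omega)(1-s\tilde v)}}{1+s}.
 \label{angle}
\end{align}
Here a tilde marks evaluation at the integration variable. The second equality
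uses $\mu/(2\nu)=\av{a(1+v)}/(1+s)$ and $v-\omega=\omega v(1-s)$.

\subsection{Global existence and asymptotics}

\begin{proposition}\label{escape}
If $\delta$ is sufficiently small in terms of $\kappa$, the solution of
\eqref{exterior} exists for all $\xi\ge\xi_c$. It satisfies $z<0$, $|s|<1$,
and $\mu<2/3$ for $\xi>\xi_c$. As $y\to\infty$,
\[
 k,n\to k_\infty\in(0,\infty),\qquad y\mu\to2M_B\in(0,\infty),\qquad
 \frac{dn}{dy}=O(y^{-2}),\qquad y^2a=O(1),\qquad s\to-1 .
\]
\end{proposition}
\begin{proof}
\textbf{Step 1. The margin on the cone.}
Since $\av{a_c}=\kappa$, formula \eqref{conevalues} gives
\[
 \nu_c=\frac{1-\kappa/3}{1+\kappa}+O(\delta),\qquad
 \frac{1-\kappa/3}{1+\kappa}>\frac13 ,
\]
with an absolute constant in the error. On the cone, $Z=\omega=\beta^2/\nu_c$.
Hence there is $\varepsilon\in(0,1/2)$, depending only on $\kappa$, such that
for all small $\delta$,
\begin{equation}\label{margin}
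 \frac\mu{2\nu}\le1-\varepsilon,\qquad Z=\omega\le1-\varepsilon
 \qquad\text{at }\xi=\xi_c .
\end{equation}

\textbf{Step 2. Bounds while $\omega<1$.}
Let $I$ be the maximal interval starting at $\xi_c$ on which the solution
exists and $\omega<1$ for all $\beta$. By \eqref{massdecay}, the first
inequality in \eqref{margin} holds on $I$. In particular, $\nu>1/3$.

At any point of $I$ where $z=0$, formula \eqref{massformula} gives
$\mu\ge J(\nu+1/3)$. Since $\mu<\nu+1/3$, we get $J<1$. Thus $h>0$ and
$z_\xi<0$ at such a point. It follows that $z<0$ for $\xi>\xi_c$, so $s<1$.
Also $s>-1$, because $\nu$ and $\sigma$ are positive. Consequently, on $I$,
\begin{equation}\label{compact}
 \tfrac16\le\sigma\le\sigma(\xi_c)e^{\xi-\xi_c},\qquad
 |z|=\frac{1-s^2}\nu\le3,\qquad 1\le c\le2,\qquad 0<a\le a_c .
\end{equation}
These bounds give $|\partial_\beta\omega|\le C_0$ with an absolute constant.
We require $C_0\delta\le\varepsilon$.

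\textbf{Step 3. Closing the bootstrap.}
Where $s\le0$, equation \eqref{algebra} gives $1-\omega\ge1/c\ge1/2$.
In particular, \eqref{omegaZ} gives $Z\le1/3$ whenever $s=0$.

Where $s\ge0$, the first term in \eqref{angle} is at most $-\varepsilon$.
The second is at most $C_0\delta\,\mu/(2\nu)\le\varepsilon$ in absolute value.
So $Z$ is nonincreasing on each interval where $s\ge0$. A maximal such interval
begins either at $\xi_c$ or at a zero of $s$. Hence $Z\le1-\varepsilon$ on it,
and \eqref{omegaZ} gives $1-\omega\ge\varepsilon/2$.

Thus $1-\omega\ge\varepsilon/2$ on all of $I$. Together with \eqref{compact},
this shows that $I=[\xi_c,\infty)$. The equation for $a$ is linear in $a$ and
preserves smoothness in $\beta$.

\textbf{Step 4. Behavior at infinity.}
By \eqref{massdecay}, $\mu_\xi\le-\varepsilon\mu/2$. Moreover,
\[
 0\le(\log k)_\xi=K\le\av{av}\le\frac\mu{2\sigma}\le3\mu .
\]
Hence $k$ increases to a finite limit $k_\infty$, and $n=\nu k\to k_\infty$.
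It follows that $\sigma\asymp y$, so $s=\nu/\sigma-1\to-1$ and
$\omega=O(1/y)$. Now
\[
 (\log(y\mu))_\xi=\frac{2\sigma\av{a(1+v)\omega}}\mu=O(1/y),\qquad
 (\log(y^2a))_\xi=2\omega=O(1/y).
\]
Both quantities therefore have positive finite limits. Finally,
$n_\xi=k(\nu_\xi+\nu K)=O(\mu)=O(1/y)$.
\end{proof}

We fix such a $\delta$. Formulas \eqref{bondi} and \eqref{kn} now define $g$
for all $u<0$ and $r\ge0$. It is smooth away from $y=y_c$.

\section{The distribution function and the naked singularity}\label{sec-physical}

\subsection{Regularity of the seeds}

\begin{proposition}\label{seeds}
The function \eqref{fdef} extends across $y=y_c$ as a $C^N$ function, and
$(g,f)$ solves \eqref{EV} on $\mathcal M$. Moreover, $f$ is bounded on
$\mathcal M$. Over each compact subset, its support is compact and avoids $p=0$.
\end{proposition}
\begin{proof}
\textbf{Step 1. Regular momentum coordinates.}
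Let $\ell$ be the angular part of the covector $p$, so $|\ell|=L$. Put
$X=-r\sigma p_r$, where $p_r$ is the component in Bondi coordinates.
Away from the center, $(X,\ell)$ with $X>0$ are $C^{N+3}$ coordinates on the
future null covectors other than the outgoing radial ones. Near those,
$\beta$ is small and $f=0$.

From \eqref{change}, $\partial_\tau+\partial_x=rz\sigma\,\partial_r$, so
$E-p_x=zX$. Together with $E^2-p_x^2=zL^2$, this gives
\begin{equation}\label{EX}
 E=\frac12\Bigl(\frac{L^2}X+zX\Bigr),\qquad
 p_x=\frac12\Bigl(\frac{L^2}X-zX\Bigr).
\end{equation}
The first formula is regular across the cone. For $E>0$, the two branches are
\[
 X=\frac{\beta^2E}{1+c}\quad\text{(outgoing)},\qquad
 X=\frac{(1+c)E}z\quad\text{(ingoing)}.
\]
The first is future directed for either sign of $z$, and the second only for
$z>0$. In the next two steps we work near the cone, with $u$ in a compact
subset of $(-\infty,0)$.

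\textbf{Step 2. The outgoing part.}
Here $\Lambda=r\sqrt{a/A}$ is positive and $C^{N+3}$ across the cone, by
Proposition~\ref{crossing}. On the support of this part, $E\asymp L\asymp X\asymp1$.
For small $|z|$, the branch condition $zX^2<L^2$ holds on a neighborhood of
that set. So the outgoing part is $C^{N+3}$.

\textbf{Step 3. The ingoing part.}
By \eqref{conormal},
\[
 \Lambda^{1-\kappa}=zB_1,\qquad B_1=(r^2B/A)^{(1-\kappa)/2}.
\]
On the support of this part, $E\asymp L\asymp z$ and $X\asymp1$. The branch
condition $zX^2>L^2$ again holds with room to spare. Set $\hat\ell=\ell/z$.
By \eqref{EX},
\[
 \frac Ez=\frac12\Bigl(X+\frac{z|\hat\ell|^2}X\Bigr),\qquad
 \beta=\frac{|\hat\ell|}{E/z}.
\]
Hence the ingoing part equals $z^qF(u,z,X,\hat\ell)$, where $F$ is supported
in $X\asymp|\hat\ell|\asymp1$. By \eqref{conormal}, applying up to $N$ of the
operators $\partial_u$, $z\partial_z$, $\partial_X$, $\partial_{\hat\ell}$ to
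$F$ gives a bounded function.

Each derivative in the regular variables therefore costs at most a factor
$1/z$. Derivatives of order $j\le N$ are $O(z^{q-j})$, and they tend to zero
at the cone because $q>N$. So the extension by zero to $z\le0$ is $C^N$.
The closure of its support has $X\asymp1$ and bounded $\ell$.

\textbf{Step 4. Conclusion.}
The support statement near the cone follows from Steps 2 and 3. Elsewhere,
$\Lambda$ is locally bounded above and below, so $E\asymp1$ on the support
and $f$ is smooth. Hence $T$ is continuous. By Lemma~\ref{reduction},
\eqref{EV} holds off the cone, and by continuity it holds on the cone.

Finally, $\Lambda^2\le u^2y^2a/A$ on both branches. This is bounded on
$\mathcal M$, by Lemma~\ref{asymptotics} and Proposition~\ref{escape}.
Since $4\kappa-2>0$, $f$ is bounded.
\end{proof}

\subsection{Incompleteness of null infinity}

\begin{proof}[Proof of Theorem~\ref{main}]
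Part (i) follows from Propositions~\ref{local}, \ref{crossing}, \ref{escape},
and \ref{seeds}. The function $\nu(y)$ is positive and continuous, and it tends
to $1$ at infinity. Also $m=|u|y\mu/2$. Thus Proposition~\ref{escape} gives (ii).

For (iii), let $y_1<y_c$ correspond to $R=1$. The curve $y=y_1$, at fixed
angles, is timelike. Its length is finite, because it is an orbit of the
scaling of $(u,r)$. Since $T$ is trace free,
\[
 \Ric_{ij}\Ric^{ij}
 =64\pi^2\iint f(p)f(\tilde p)\,g(p,\tilde p)^2\,d\varpi\,d\tilde\varpi>0
\]
on this curve. By scaling, this quantity is a constant times $|u|^{-4}$.

Suppose a future development of the initial cone, with a $C^2$ metric,
properly extends $\mathcal M$. Follow a future timelike curve from $\mathcal M$
to its first point $Q$ outside $\mathcal M$. The causal past $J^-(Q)$ in the
development is compact. Along the curve, $u$ increases to a limit $u_*\le0$.

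If $u_*<0$, then $r$ is unbounded on the curve. Following ingoing radial rays
backward shows that $J^-(Q)$ contains points of the initial cone with
arbitrarily large $r$. This contradicts compactness.

If $u_*=0$, following outgoing radial rays backward shows that $J^-(Q)$
contains the whole center. Ingoing radial rays from $y=y_1$ reach the center
at negative $u$, because $n-2y=y(s-1)>0$ for $y<y_c$. Hence $J^-(Q)$ contains
the curve $y=y_1$, on which the curvature is unbounded. This is also
impossible, and (iii) follows.

For (iv), the affine generator of a cone is $-\nabla u=k^{-1}\partial_r$.
Its affine parameter $\int k\,dr$ is unbounded. Along an ingoing radial null
geodesic with affine parameter $\lambda$, put $w=-p_r$. Hamilton's equations give
\[
 \frac{du}{d\lambda}=\frac wk,\qquad \frac{dr}{du}=-\frac n2,\qquad
 \frac{d\log w}{du}=\frac1{2|u|}\frac{dn}{dy}.
\]
The normalization means $w=k$ at $u=-1$. Since $n$ is bounded, a geodesic that
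starts at large $r$ stays at large $r$ for $-1\le u<0$. By
Proposition~\ref{escape}, $d\log w/du=O(|u|/r^2)$ along it. So $w/k\asymp1$
uniformly, and the affine length $\int_{-1}^0(k/w)\,du$ is uniformly bounded.
\end{proof}

\section{Compactly supported Cauchy data}\label{sec-cauchy}

We use the standard local theory of the Einstein--Vlasov system
\cite{ChoquetBruhat}, in the following form. Consider smooth data satisfying
the constraints, with $f$ compactly supported away from $p=0$. They have a
smooth globally hyperbolic development, which inherits their symmetries.
If two smooth data sets agree on an open set, their developments agree near
that set. This is the only external result used in the paper.

\begin{proof}[Proof of Theorem~\ref{cauchy}]
\textbf{Step 1. The Schwarzschild slices.}
These slices are generated by the integral curves of $\nabla r$. In the
spacetime \eqref{bondi}, such a curve satisfies $du/dr=-1/n$. Hence
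\[
 \frac{d\log y}{d\log r}=1-\frac yn=\frac s{1+s}.
\]
By Lemma~\ref{bounds} and Proposition~\ref{escape}, $s$ has a first zero
$y_S$, and $y_S>y_c$. The slices issuing from the center foliate
$\{y<y_S\}$, and each extends to $r=\infty$. They are scaled copies of one
another. As their central time tends to zero, they converge, locally in $r>0$,
to the slice $S=\{y=y_S\}$. The solution is smooth near $S$. On $S$, the ratio
$\mu$ has a constant value $\mu_S\in(0,1)$.

\textbf{Step 2. Truncation on the limiting slice.}
Choose $\chi\in C_c^\infty((0,4))$ with
\[
 0\le\chi<1/\mu_S,\qquad \chi=1\ \text{on }[1,3],\qquad \int_0^1\chi\,dr=1 .
\]
Express $f|_S$ in the orthonormal frame of the slice and multiply it by
$\chi(r)$. This gives a smooth function with compact support in
$\mathbb R^3\times(\mathbb R^3\setminus\{0\})$.

On a Schwarzschild slice, the constraints determine the remaining data from
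$f$. The mass is the integral of $4\pi r^2$ times the energy density. The only
nonzero component of the second fundamental form is the radial one, which is
determined pointwise by $r$, $m$, and the momentum density. The new mass is
\[
 \frac{\mu_S}2\int_0^r\chi\,dr'.
\]
So the new data have $\sup\mu<1$, and they agree with the old data on
$1\le r\le3$.

Their development is flat near the center and Schwarzschild for large $r$.
For a short time it therefore carries Schwarzschild coordinates, normalized at
infinity, with $t=0$ on the given slice and $\sup\mu<1$. It agrees with the
self-similar solution near $S\cap\{r=2\}$.

\textbf{Step 3. Gluing.}
For $-t_*\le t<0$, with $t_*$ small, use the truncated solution on $r\ge2$
and the self-similar solution on $r\le2$. The two solutions and their slicings
agree near $r=2$, so the time $t$ also labels the inner slices. We obtain a
classical solution in Schwarzschild coordinates with $\sup\mu<1$.
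By Proposition~\ref{seeds}, $f(-t_*)$ is $C^N$ and compactly supported away
from $p=0$.

Each slice with $t$ close to zero contains a sphere with $y=y_1$, and $u\to0$
on these spheres as $t\uparrow0$. Thus $\Ric_{ij}\Ric^{ij}\to\infty$ there.
If $\mathcal P(t)$ is the largest momentum in the support, then
$\Ric_{ij}\Ric^{ij}\le C\|f\|_\infty^2\mathcal P(t)^8$. Hence
$\mathcal P(t)\to\infty$. A translation of $t$ completes the proof.
\end{proof}

\appendix
\section{The stress tensor and the Einstein tensor}\label{appendix}

Both calculations are valid for either sign of $z$ in \eqref{metric}.

\subsection{The moments}

Parametrize a branch by $p_\tau$ and the angular components of $p$. Up to the
area element of the unit sphere, $|\det g|^{1/2}=|z|r^4$. Also
$|p^x|=cE/(|z|r^2)$. After integration over the direction of the angular
momentum,
\[
 d\varpi=\frac{2\pi L\,dL\,dE}{|z|r^4\,|p^x|}
        =\frac{2\pi E\beta}{r^2c}\,d\beta\,dE .
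\]
On each branch, $\Lambda$ is independent of $E$ at fixed $\beta$. So
\eqref{fdef} gives
\[
 \int fE^3\,dE=\frac{A\Gamma(\beta)\Lambda^2}{8\pi^2\beta}.
\]
Since $A\Lambda^2/r^2$ equals $a$ or $b$, and $(p_\tau,p_x)=(-E,\pm cE)$,
we obtain
\begin{equation}\label{Tcomponents}
 4\pi T_{\tau\tau}=\Sigma,\qquad 4\pi T_{\tau x}=-J,\qquad 4\pi T_{xx}=P .
\end{equation}

\subsection{The curvature}

For indices $i,j\in\{\tau,x\}$, the Einstein tensor of a spherically symmetric
metric is
\[
 G_{ij}=-\frac2r\bigl(\nabla_i\nabla_jr-g_{ij}\Box r\bigr)
        +\frac{\nu-1}{r^2}\,g_{ij},
\]
where $\nabla$ and $\Box$ refer to the two-dimensional metric
$zr^2(-d\tau^2+dx^2)$. The function $\frac12\log|zr^2|$ has $\tau$-derivative
$-1$ and $x$-derivative $s-h$. Therefore
\begin{gather*}
 \nabla_\tau\nabla_xr=(s-h)r,\qquad \nabla_\tau\nabla_\tau r=-s(s-h)r,\\
 \nabla_x\nabla_xr=\bigl(s'+s^2-1-s(s-h)\bigr)r .
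\end{gather*}
Substitution gives
\begin{equation}\label{Gcomponents}
 \begin{aligned}
 G_{\tau x}&=-2(s-h),\\
 G_{xx}&=2s(s-h)+s^2-1-z,\\
 G_{\tau\tau}&=-2\bigl(s'+s^2-1-s(s-h)\bigr)-(s^2-1-z).
 \end{aligned}
\end{equation}
Equating \eqref{Gcomponents} with $8\pi T$ gives, in order, \eqref{flux},
\eqref{constraint}, and \eqref{density}.

\end{document}
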